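# Controllability of the Stochastic Navier–Stokes Equations via a Single Control in the Diffusion Term

Claude

*Autonomous unpublished manuscript*

**Abstract.** A linear stochastic parabolic equation cannot be steered to zero without a control in the drift, because the diffusion term does not affect the mean of the state. We show that the Navier–Stokes equations on the two- and three-dimensional torus need no drift control. One adapted, square-integrable control in the diffusion term, supported in an arbitrary nonempty open set, steers arbitrarily large initial states exactly to any regular uncontrolled trajectory, almost surely and in any prescribed time. In particular, it brings the fluid to rest. It also gives mean-square approximate controllability to all random targets. If the control acts on the whole torus, then every bounded, sufficiently smooth random target is reached exactly, for any Lipschitz noise coefficient.

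The control consists of high-frequency pulses with random signs. Viscosity erases each pulse but leaves the effect of its Reynolds stress, which does not depend on the sign.

## 1. Introduction

This paper concerns the controllability of the stochastic Navier–Stokes equations when no control is allowed in the drift. Fix $T>0$ and $d\in\{2,3\}$, and put $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. Let $W$ be a real Brownian motion on a complete probability space $(\Omega,\mathcal F,\mathbb P)$, with augmented natural filtration $\mathbb F=\{\mathcal F_t\}$. For a separable Hilbert space $E$, we write $L^2_{\mathbb F}(0,T;E)$ for the square-integrable predictable processes and $L^p_{\mathcal F_t}(\Omega;E)$ for the $\mathcal F_t$-measurable elements of $L^p(\Omega;E)$.

Let $H$ be the space of real, divergence-free, mean-zero vector fields in $L^2(\mathbb T^d)$, and let $\mathcal P$ be the Leray projector. Set
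$$B(y,z)=\mathcal P(y\cdot\nabla z),\qquad B(y)=B(y,y),\qquad D\psi=\tfrac12(\nabla\psi+\nabla\psi^{\top}),\qquad(\operatorname{div}R)_i=\sum_j\partial_jR_{ij}.$$
For scalar, vector or matrix fields and $s\in\mathbb R$, put
$$\|u\|_s=\sum_{k\in\mathbb Z^d}(1+|k|)^s|\widehat u(k)|,\qquad \|u\|=\|u\|_0 .$$
The real, divergence-free, mean-zero fields with $\|u\|_s<\infty$ form the space $X^s$, and $X=X^0$. Elements of $X$ are continuous, and $H^{s+2}\cap H\subset X^s$ for $s\ge-2$.

Given a nonempty open set $G_0\subset\mathbb T^d$, consider the control system
$$\begin{cases}dy=\bigl(\Delta y-B(y)\bigr)\,dt+\mathcal P\bigl[\mathbf 1_{G_0}\bigl(g(t,x,y)+v\bigr)\bigr]\,dW(t)&\text{in }(0,T],\\ y(0)=y_0.\end{cases}\tag{1.1}$$
The only control is $v\in L^2_{\mathbb F}(0,T;L^2(G_0;\mathbb R^d))$. The given random coefficient $g$ is predictable and uniformly Lipschitz in $y$, and $g(\cdot,\cdot,0)$ is bounded.

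A *regular solution* is an adapted process with continuous paths in $X$ that is bounded by a deterministic constant and satisfies (1.1) in the sense of distributions. Such a process is a variational solution. Itô's formula for the $L^2$ norm of a difference shows that each control has at most one regular solution. To control (1.1), it suffices to construct $\sigma\in L^2_{\mathbb F}(0,T;H)$, vanishing outside $G_0$, together with a regular solution of
$$dy=\bigl(\Delta y-B(y)\bigr)\,dt+\sigma\,dW(t),\tag{1.2}$$
and then to take $v=\sigma-g(\cdot,\cdot,y)$ on $G_0$.

Our aim is to prescribe $y(T)$ almost surely. Neither term of the drift permits this alone. Without $B$, one has $\mathbb Ey(T)=e^{T\Delta}y_0$ for every $\sigma$. Without $\Delta$, the expected energy of a smooth solution cannot decrease.

The two terms together allow the following mechanism. In a very short time, the noise adds to the state a field $\pm\phi$ whose amplitude and frequency are both of order $N$. The sign is random. Viscosity removes this field in a time of order $N^{-2}$. During that time its Reynolds stress $\phi\otimes\phi$, of size $N^2$, changes the large-scale flow by an amount of order one, and the change is the same for both signs. A finite sequence of such pulses imitates any impulse $\mathcal P\operatorname{div}R$, where $R$ is a smooth symmetric matrix field supported in a ball of $G_0$.

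Two difficulties remain. First, the imitation is only approximate. Reaching a target exactly takes infinitely many pulses, and their errors, durations and energies must all be summable. Second, a localized stress exerts no net force and no net torque, so the deterministic theorems for general localized forces cannot be quoted. We prove the global approximate controllability by stresses that we need.

We obtain three results.

1. For every nonempty open $G_0$ and every $T>0$, system (1.1) is globally exactly controllable to regular uncontrolled trajectories, and hence null controllable. It is also approximately controllable in mean square. See Theorem 3.1.
2. For small data, null control can be achieved at the cost $\mathbb E\int_0^T\|\sigma\|_{L^2}^2dt\le\|y_0\|^{1-\delta}$, for every $\delta\in(0,1)$. No exponent above one is possible. See Theorem 3.1(iii).
3. If $G_0=\mathbb T^d$, every bounded, sufficiently smooth $\mathcal F_T$-measurable target is reached exactly. See Theorem 4.1.

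Tang and Zhang [TZ] proved null controllability of linear stochastic parabolic equations with a localized drift control and a diffusion control on the whole domain. Globally Lipschitz nonlinearities were treated with two controls in [HLP]. Our starting point is the work of Lü and Wang [LW1]. They lift samplewise deterministic controls of linear systems to adapted ones, and use the diffusion control to supply the martingale correction.

Whether one control suffices has so far been studied for the drift control. The answer is positive for spatially constant noise coefficients [L] and for certain spatially varying ones [LW2, HP]. It is negative for general smooth coefficients [HL]. We treat the opposite choice, which the nonlinearity makes possible. Noise has previously been used to stabilize fluid equations asymptotically [BD] and to prevent blow-up [CL, BK]. We know of no earlier result that prescribes the terminal state of the Navier–Stokes equations through the diffusion term alone.

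Global controllability by a localized deterministic force is due to Coron and Fursikov [CF] and to Fursikov and Imanuvilov [FI] on the torus. It was recently announced for no-slip walls in [LLWZ]. We borrow several deterministic ideas. Decaying high-frequency shear flows generate prescribed low frequencies in [BP, CP, CDP], and the decomposition of a stress into rank-one pieces is standard in convex integration [DS]. Our global step combines Coron's return method (see also [N]) with saturation in the sense of [AS]. Our local step uses impulse controls as in [PWX], analytic smoothing as in [LW2], and a time iteration of Lebeau–Robbiano type [LR]. Linear control by a symmetric stress also appears in [GS, §2.3].

Section 2 constructs the pulses and shows how they realize a stress. Section 3 treats an arbitrary control region, and Section 4 treats random targets. Appendix A proves the density lemma used in the global step.

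## 2. Framework: Random-Sign Pulses and Realization of Stresses

Fix an integer $m\ge2$ and put $J=2m+1$. Let $\bar y$ be a continuous path in $X^J$ with $\|\bar y(t)\|_J\le\bar r$. In this section, constants depend only on $d,m,\bar r$ and $G_0$.

### 2.1. Basic estimates

Peetre's inequality and the Fourier representation of the heat semigroup give, for $s\in\mathbb R$, $j\ge0$ and $0<t\le1$,
$$\|uw\|_s\le\|u\|_{|s|}\|w\|_s,\qquad \|B(u,w)\|_{s-1}+\|B(w,u)\|_{s-1}\le2\|u\|_{|s|}\|w\|_s,\tag{2.1}$$
$$\|e^{t\Delta}u\|_{s+j}\le C_jt^{-j/2}\|u\|_s,\qquad\|e^{t\Delta}u-u\|\le t\|u\|_2.\tag{2.2}$$
Also, $e^{t\Delta}$ is a contraction on $X$. Since $t^{-1/2}$ is integrable, the equations below are locally well posed in $X$ by Picard iteration. Their mild solutions continue while bounded, depend continuously on the data, and are adapted when the data are. Unforced solutions are smooth for positive times.

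Write $L_Vu=B(V,u)+B(u,V)$, and let $U(t,s)$ be the evolution operator of $\Delta-L_{\bar y(t)}$. For $-2m\le\nu\le0$, the operator $L_{\bar y}$ maps $X^\nu$ boundedly into $X^{\nu-1}$. Duhamel's formula shows that $U(t,s)$ is bounded on $X^\nu$ and maps it into $X^{\nu+1/2}$ with norm at most $C(t-s)^{-1/4}$. Composing these bounds gives
$$\|U(t,s)u\|\le C(t-s)^{-j/2}\|u\|_{-j},\qquad j=0,\dots,2m,\quad 0<t-s\le1.\tag{2.3}$$

### 2.2. The effect of one pulse

Let $e$ be one of the $d^2$ vectors $\mathbf e_i$ or $\mathbf e_i\pm\mathbf e_j$, $i<j$, where $\mathbf e_i$ is the standard basis. For each such $e$, fix a nonzero $\eta\in\mathbb Z^d$ orthogonal to it. Given a real function $a$ and an integer $N\ge2$, define
$$\phi=\frac2{|\eta|}\operatorname{div}\bigl[a\sin(N\eta\cdot x)\,(e\otimes\eta-\eta\otimes e)\bigr].\tag{2.4}$$
This field is divergence-free, has mean zero, and is supported in $\operatorname{supp}a$.

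A *switch* is a continuous function $M:[0,\infty)\to[-1,1]$ with $M(0)=0$ that is identically $1$ or identically $-1$ on $[N^{-3},\infty)$. A *pulse* is the forcing $\phi\,dM$ in the equation
$$du=\bigl(\Delta u-L_{\bar y}u-B(u)+f\bigr)\,dt+\phi\,dM,\qquad 0\le t\le1/N,\tag{2.5}$$
where $f\in L^\infty(0,1/N;X)$. We read (2.5) as an equation for $u-M\phi$, so $M$ need not have any further regularity.

**Lemma 2.1.** *There are $\alpha_0\in(0,1]$ and $C>0$ with the following property. Suppose that*
$$\|a\|_J\le\alpha\le\alpha_0,\qquad\|u(0)\|+\alpha^2+\int_0^{1/N}\|f\|\,dt\le r,\qquad N\ge C(1+r)^2.$$
*Then, for every switch, the solution of (2.5) exists on $[0,1/N]$, satisfies $\|u(t)\|\le C(\alpha N+r)$, and*
$$\bigl\|u(1/N)-e^{\Delta/N}u(0)+\mathcal P\operatorname{div}(a^2e\otimes e)\bigr\|\le C\bigl(\alpha N^{1-m}+N^{-1/2}r(1+r)\bigr)+\int_0^{1/N}\|f\|\,dt.\tag{2.6}$$

*Proof.* Put $\mu=N^2|\eta|^2$ and $h(t)=(1+N^2t)^{-m}$. Splitting the integrals at $t/2$ gives
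$$N^2\int_0^th(t-s)h(s)\,ds\le Ch(t),\qquad N\int_0^t\frac{h(s)}{\sqrt{t-s}}\,ds\le\frac C{\sqrt{1+N^2t}}.\tag{2.7}$$

**Step 1. Describe the amplitude.** Let
$$\kappa(t)=M(t)-\mu\int_0^te^{-\mu(t-s)}M(s)\,ds,$$
so that $d\kappa=-\mu\kappa\,dt+dM$. We have $|\kappa|\le2$ and $|\kappa(N^{-3})|=1+O(N^{-1})$. After time $N^{-3}$, the function $\kappa$ decays exponentially at the rate $\mu$. Hence, uniformly over all switches,
$$|\kappa(t)|\le Ch(t),\qquad\int_0^{1/N}2\mu\kappa^2\,dt=1+O(N^{-1}).\tag{2.8}$$

**Step 2. Estimate the linear response.** Let $w$ solve $dw=(\Delta-L_{\bar y})w\,dt+\phi\,dM$ with $w(0)=0$. Then
$$w(t)-\kappa(t)\phi=\int_0^t\kappa(s)\,U(t,s)(\Delta+\mu-L_{\bar y(s)})\phi\,ds.$$
By (2.1), any function $b$ satisfies $\|b\,e^{\pm iN\eta\cdot x}\|_s\le CN^s\|b\|_{|s|}$ for $|s|\le J$. Moreover,
$$(\Delta+\mu)\bigl(a\sin(N\eta\cdot x)\bigr)=\Delta a\,\sin(N\eta\cdot x)+2N(\eta\cdot\nabla a)\cos(N\eta\cdot x).$$
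It follows that $\|(\Delta+\mu-L_{\bar y})\phi\|_{-j}\le C\alpha N^{2-j}$ for $j=0$ and $j=2m$. By (2.3), the integrand above has norm at most $C\alpha N^2h(s)h(t-s)$. Thus $\|w-\kappa\phi\|\le C\alpha h$.

Since $e\cdot\eta=0$, the field $\phi$ differs from
$$\phi_0=2\sqrt\mu\,a\cos(N\eta\cdot x)\,e$$
by $O(\alpha)$ in the norm $\|\cdot\|$. Therefore
$$\|w(t)-\kappa(t)\phi_0\|\le C\alpha h(t),\qquad\|w(t)\|\le C\alpha Nh(t).\tag{2.9}$$

**Step 3. Compute the Reynolds stress.** We have
$$\kappa^2\phi_0\otimes\phi_0=2\mu\kappa^2\bigl(1+\cos(2N\eta\cdot x)\bigr)a^2e\otimes e.$$
Orthogonality also gives
$$\operatorname{div}\bigl(a^2\cos(2N\eta\cdot x)\,e\otimes e\bigr)=(e\cdot\nabla a^2)\cos(2N\eta\cdot x)\,e,$$
whose $\|\cdot\|_{-1}$ norm is at most $C\alpha^2/N$. Put $F=\mathcal P\operatorname{div}(a^2e\otimes e)$. Using (2.8) and (2.9), we obtain
$$B(w)=2\mu\kappa^2F+E,\qquad\|E(t)\|_{-1}\le C\alpha^2Nh(t),\qquad\|F\|_2\le C\alpha^2.$$

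**Step 4. Estimate the remainder.** The function $z=u-w$ satisfies
$$z(t)=e^{t\Delta}u(0)+\int_0^te^{(t-s)\Delta}\bigl(f-2\mu\kappa^2F\bigr)\,ds-Q(t),\tag{2.10}$$
where
$$Q(t)=\int_0^te^{(t-s)\Delta}\bigl(E+L_wz+L_{\bar y}z+B(z)\bigr)\,ds.$$
Let $\zeta(t)=\sup_{[0,t]}\|z\|$. By (2.1), (2.2), (2.7) and (2.9), for $t\le1/N$,
$$\|Q(t)\|\le C\frac{\alpha^2+\alpha\zeta(t)}{\sqrt{1+N^2t}}+CN^{-1/2}\zeta(t)\bigl(1+\zeta(t)\bigr).\tag{2.11}$$
Thus $\zeta\le C_1r+C\alpha\zeta+CN^{-1/2}\zeta(1+\zeta)$. If $\alpha_0$ is small and $N/(1+r)^2$ is large, a continuity argument gives $\zeta\le2C_1r$. This proves existence and the bound on $u$.

At $t=1/N$, estimate (2.11) gives $\|Q\|\le CN^{-1/2}r(1+r)$. By (2.2) and (2.8), the term containing $F$ in (2.10) equals $-F+O(\alpha^2/N)$. Finally, $\|w(1/N)\|\le C\alpha N^{1-m}$ by (2.9). This proves (2.6). ∎

### 2.3. Realization of a symmetric stress

After a translation, we may fix concentric balls $G_2\Subset G_1\Subset G_0$ centered at the origin, of radii less than one. Choose $\chi\in C_c^\infty(G_0)$ equal to one on $G_1$. If $G_0=\mathbb T^d$, take $\chi\equiv1$. A *stress* is a real symmetric matrix field $R$ with $\|R\|_J<\infty$ and $\chi R=R$.

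**Proposition 2.2.** *There are $\beta_0\in(0,1]$ and $C>0$ with the following property. Let $R$ be a stress, put $t_*=d^2/N$, and suppose that*
$$\|R\|_J\le\beta\le\beta_0,\qquad\|u(0)\|\le r,\qquad\int_0^{t_*}\|f\|\,dt\le\beta,\qquad N\ge C(1+r)^2.$$
*There are $d^2$ fields $\phi_l$ of the form (2.4), supported in $G_0$ and depending continuously on $R$, with $\|\phi_l\|\le CN\sqrt\beta$. If they are applied as consecutive pulses, with arbitrary switches, then $\|u(t)\|\le C(r+N\sqrt\beta)$ on $[0,t_*]$, and*
$$\bigl\|u(t_*)-e^{t_*\Delta}u(0)+\mathcal P\operatorname{div}R\bigr\|\le C\Bigl(\sqrt\beta N^{1-m}+N^{-1/2}(1+r)(r+\beta)+\int_0^{t_*}\|f\|\,dt\Bigr).\tag{2.12}$$

*Proof.* Write
$$R+2d\beta\operatorname{Id}=\sum_i(2\beta+R_{ii})\,\mathbf e_i\otimes\mathbf e_i+\frac12\sum_{i<j}\sum_\pm(2\beta\pm R_{ij})(\mathbf e_i\pm\mathbf e_j)\otimes(\mathbf e_i\pm\mathbf e_j)=:\sum_{l=1}^{d^2}c_l\,e_l\otimes e_l.$$
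The norm $\|\cdot\|_J$ is an algebra norm. The binomial series therefore shows that $a_l=\chi\sqrt{c_l}$ depends continuously on $R$ and satisfies $\|a_l\|_J\le C\sqrt\beta$. Since $\mathcal P$ annihilates gradients,
$$\sum_l\mathcal P\operatorname{div}(a_l^2e_l\otimes e_l)=\mathcal P\operatorname{div}(R+2d\beta\chi^2\operatorname{Id})=\mathcal P\operatorname{div}R.$$

Put $r_1=r+\beta+\sqrt\beta N^{1-m}$, so that $r_1\le r+2$. Apply Lemma 2.1 successively to the pairs $(a_l,e_l)$, with $\alpha=C\sqrt\beta$. By induction, the state at the start of each pulse has norm at most $Cr_1$. Since $N^{-1/2}(1+r)\le1$, each error is bounded by the right-hand side of (2.12).

Add the errors, using that the heat semigroup is a contraction. By (2.2), it changes each term $\mathcal P\operatorname{div}(a_l^2e_l\otimes e_l)$ by $O(\beta/N)$ during the subsequent pulses. This gives (2.12). ∎

We say that these pulses *realize* $R$. They are produced by Brownian motion as follows. For a pulse starting at time $t_0$, take
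$$M(t)=\mathbb E\bigl[\operatorname{sgn}\bigl(W(t_0+N^{-3})-W(t_0)\bigr)\bigm|\mathcal F_{t_0+t}\bigr]=\int_{t_0}^{t_0+t}\gamma\,dW.$$
Almost every path of $M$ is a switch. The integrand $\gamma$ is independent of $\mathcal F_{t_0}$, and $\mathbb E\int\gamma^2dt=1$. For a bounded $\mathcal F_{t_0}$-measurable field $\phi$, the pulse is thus $\sigma\,dW$ with $\sigma=\gamma\phi$.

Consequently, a random stress can be realized whenever it is known at the start of the first pulse and $\beta,r,N$ are deterministic. The estimates of Proposition 2.2 then hold almost surely, and the cost is
$$\mathbb E\int\|\sigma\|_{L^2}^2\,dt\le CN^2\beta.\tag{2.13}$$

## 3. Controllability to Trajectories from an Arbitrary Open Set

### 3.1. Formulation of the problem and the controllability result

A *regular trajectory* is a solution $\bar y\in C([0,T];X)$ of $\partial_t\bar y=\Delta\bar y-B(\bar y)$.

**Theorem 3.1.** *Let $G_0\subset\mathbb T^d$ be nonempty and open, let $T>0$, and let $y_0\in X$.*

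*(i) For every regular trajectory $\bar y$, there is a control for which (1.1) has a regular solution with $y(T)=\bar y(T)$ almost surely. In particular, (1.1) is null controllable.*

*(ii) For every $\xi\in L^2_{\mathcal F_T}(\Omega;H)$ and $\varepsilon>0$, there is a control for which (1.1) has a regular solution with $\mathbb E\|y(T)-\xi\|_{L^2}^2<\varepsilon$.*

*(iii) Let $\delta\in(0,1)$. If $\|y_0\|$ is sufficiently small, depending on $\delta,T,G_0$, then a null control can be chosen with*
$$\mathbb E\int_0^T\|g(t,\cdot,y)+v\|_{L^2(G_0)}^2\,dt\le\|y_0\|^{1-\delta}.$$
*This fails if $1-\delta$ is replaced by any exponent greater than one.*

**Remark 3.2.** The theorem also yields null control of all data $y_0\in H$. One first cancels the noise and follows a Leray solution up to a time before $T$ at which it is smooth. The condition of zero mean is necessary, since $\int y\,dx$ is a martingale. We do not treat domains with boundary, nor a noise acting outside $G_0$.

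### 3.2. Exact controllability near a trajectory

In this subsection, $\bar y$ solves the unforced equation on a compact interval $I$ and satisfies
$$\sup_{t\in I}\sum_ke^{\rho|k|}|\widehat{\bar y}(t,k)|<\infty\quad\text{for some }\rho>0.\tag{3.1}$$
By the analyticity theorem of Foias and Temam [FT], every regular trajectory satisfies (3.1) on $[T/2,T]$. Constants may now depend on $\bar y$.

We use the following standard propagation of smallness for analytic functions ([AEWZ, Theorem 4]; see [LW2, §3.1] for the periodic form). There are $C>0$ and $\vartheta\in(0,1)$, depending on $\rho$ and $G_2$, such that
$$\|F\|_{L^2(\mathbb T^d)}\le C\|F\|_{L^2(G_2)}^\vartheta\,\|e^{\rho|\nabla|/2}F\|_{L^2(\mathbb T^d)}^{1-\vartheta}.\tag{3.2}$$

**Lemma 3.3.** *There are $C_0,q\ge1$ with the following property. For $\tau,\lambda\in(0,1]$ and $[t,t+\tau]\subset I$, there is a linear map $u\mapsto R$ from $X$ to the stresses such that*
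$$\|R\|_J\le C_0e^{C_0/\tau}\lambda^{-q}\|u\|,\qquad\bigl\|U(t+\tau,t)(u-\mathcal P\operatorname{div}R)\bigr\|\le C_0\tau^{-1}\lambda\|u\|.$$

*Proof.* **Step 1. Observe the symmetric gradient.** Regard $U=U(t+\tau/2,t)$ as an operator on $H$. The adjoint of $L_{\bar y}$ sends $\psi$ to the projection onto $H$ of $-2(D\psi)\bar y$.

Let $\psi(s)$, $0\le s\le\tau/2$, be the solution of the adjoint equation in reversed time, and put $\widetilde\psi(s)=e^{(2\rho s/\tau)|\nabla|}\psi(s)$. By (3.1), the energy estimate, justified by Galerkin approximation, reads
$$\frac12\frac d{ds}\|\widetilde\psi\|_{L^2}^2+\|\nabla\widetilde\psi\|_{L^2}^2\le\Bigl(\frac{2\rho}\tau+C\Bigr)\|\nabla\widetilde\psi\|_{L^2}\|\widetilde\psi\|_{L^2}.$$
Hence
$$\|e^{\rho|\nabla|}U^*\psi\|_{L^2}\le e^{C/\tau}\|\psi\|_{L^2},\qquad\psi\in H.\tag{3.3}$$

Choose a nonnegative $\chi_1\in C_c^\infty(G_1)$ equal to one on $G_2$. Every smooth $\psi\in H$ satisfies $\|\psi\|_{L^2}^2\le2\|D\psi\|_{L^2}^2$. Applying (3.2) to $DU^*\psi$ and using Young's inequality, we get
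$$\|U^*\psi\|_{L^2}^2\le\mathfrak q(\psi,\psi),\qquad\mathfrak q(\psi,\psi'):=K^2\int\chi_1\,DU^*\psi:DU^*\psi'\,dx+\lambda^2\langle\psi,\psi'\rangle,$$
where $K=Ce^{C/\tau}\lambda^{-(1-\vartheta)/\vartheta}$.

**Step 2. Construct the stress.** Let $\psi\in H$ be the solution of $\mathfrak q(\psi,\psi')=\langle u,U^*\psi'\rangle$ for all $\psi'\in H$. Taking $\psi'=\psi$ gives $\lambda\|\psi\|_{L^2}\le\|u\|_{L^2}$.

Set $R=-K^2\chi_1DU^*\psi$. The first estimate follows from (3.3). The equation for $\psi$ says that
$$U(u-\mathcal P\operatorname{div}R)=\lambda^2\psi,$$
and this field has $L^2$ norm at most $\lambda\|u\|_{L^2}$. Since $H\subset X^{-2}$, the second estimate follows from (2.3) on $[t+\tau/2,t+\tau]$. ∎

**Proposition 3.4.** *Let $\delta\in(0,1)$ and $T'>0$. There is $\varepsilon_0>0$ with the following property. Suppose that $[t_0,t_0+T']\subset I$, that $y(t_0)$ is $\mathcal F_{t_0}$-measurable, and that $\|y(t_0)-\bar y(t_0)\|\le\varepsilon\le\varepsilon_0$ almost surely. Then there is $\sigma$, supported in $G_0$, for which (1.2) has a regular solution with*
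$$y(t_0+T')=\bar y(t_0+T')\quad\text{a.s.},\qquad\mathbb E\int_{t_0}^{t_0+T'}\|\sigma\|_{L^2}^2\,dt\le\varepsilon^{1-\delta}.$$

*Proof.* Put $\theta=\delta/4$ and choose $m$ with $\theta(m-1)\ge1$. During each pulse, the difference $u=y-\bar y$ solves (2.5) with $f=0$. We shift the time origin to $t_0$ and take $\varepsilon$ small throughout.

**Step 1. Reduce the error superlinearly.** With $C_0,q$ from Lemma 3.3, set
$$\theta'=\frac\theta{32q},\qquad\lambda=\varepsilon^{\theta'},\qquad\tau=\frac{32C_0}{\theta\log(1/\varepsilon)},\qquad\beta=\varepsilon^{1-\theta/8},\qquad N=\lceil\varepsilon^{-\theta}\rceil.$$
The stress associated with $u(0)$ by Lemma 3.3 satisfies $\|R\|_J\le C_0\varepsilon^{1-\theta/16}\le\beta$. Realize it on $[0,t_*]$, where $t_*=d^2/N<\tau$.

We have $\sqrt\beta N^{1-m}+N^{-1/2}\beta\le2\varepsilon^{1+3\theta/8}$. Moreover,
$$\|U(t_*,0)-e^{t_*\Delta}\|_{X\to X}\le CN^{-1/2},\qquad\|(e^{t_*\Delta}-1)\mathcal P\operatorname{div}R\|\le C\beta/N.$$
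Hence (2.12) gives
$$u(t_*)=U(t_*,0)\bigl(u(0)-\mathcal P\operatorname{div}R\bigr)+O(\varepsilon^{1+3\theta/8})\quad\text{in }X.$$

Take $\sigma=0$ on $[t_*,\tau]$. By Duhamel's formula and (2.3), the norm of $u$ stays below $C\beta$ on this interval, and $B(u)$ contributes $O(\beta^2)$. Lemma 3.3 now yields
$$\|u(\tau)\|\le C\bigl(\tau^{-1}\varepsilon^{1+\theta'}+\varepsilon^{1+3\theta/8}+\beta^2\bigr)\le\varepsilon^{1+\theta'/2}\quad\text{a.s.}$$
By Proposition 2.2 and (2.13), both $\sup_{[0,\tau]}\|u\|^2$ and the cost are at most $CN^2\beta\le\varepsilon^{1-3\theta}$.

**Step 2. Iterate.** Repeat Step 1 with $\varepsilon_n=\varepsilon^{(1+\theta'/2)^n}$, $n\ge0$. The durations are deterministic and form a geometric series with sum $O(1/\log(1/\varepsilon))<T'$. The total cost is at most $\sum_n\varepsilon_n^{1-3\theta}\le\varepsilon^{1-\delta}$.

The difference $u$ tends to zero in $X$ at the accumulation time. By continuity, the equation holds up to that time. We extend $u$ and $\sigma$ by zero afterwards. ∎

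### 3.3. Global approximate controllability

Here we take $\bar y=0$, $f=0$ and $m=2$ in (2.5). A *program* is a finite sequence of deterministic pulses supported in $G_0$, separated by periods without forcing.

For $y,\widetilde y\in X$ and $\tau\ge0$, write $y\xrightarrow{\tau}\widetilde y$ if the following holds for every $\varepsilon>0$. There are a program of duration at most $\tau+\varepsilon$ and a neighborhood of $y$ in $X$ such that, for all initial states in this neighborhood and all switches, the solution exists, is uniformly bounded, and ends within $\varepsilon$ of $\widetilde y$.

This relation has three immediate properties.

* **(a)** It is transitive, with the times adding, and it is preserved under limits of $(\tau,\widetilde y)$.
* **(b)** It holds if the unforced solution goes from $y$ to $\widetilde y$ in time $\tau$.
* **(c)** $y\xrightarrow{0}y+\mathcal P\operatorname{div}R$ for every symmetric $R\in C_c^\infty(G_1)$.

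For small $R$, property (c) follows by applying (2.12) to $-R$ and letting $N\to\infty$. The general case follows by repetition.

Let $\mathcal D$ be the space of smooth fields in $H$, with the $C^\infty$ topology. Define
$$\mathcal S=\bigl\{w\in\mathcal D:\ y\xrightarrow{0}y+cw\ \text{ for all }y\in\mathcal D,\ c\in\mathbb R\bigr\}.$$
By (a), this is a closed subspace of $\mathcal D$. For $V\in\mathcal D$, we have $|\langle L_Vw,w\rangle_{H^s}|\le C\|w\|_{H^s}^2$ for every integer $s\ge0$. The linearized Euler equation therefore defines a group $e^{tL_V}$ on $\mathcal D$.

**Lemma 3.5.** *If $V$, $\Delta V$ and $B(V)$ belong to $\mathcal S$, then $e^{tL_V}\mathcal S\subset\mathcal S$ for all $t\in\mathbb R$.*

*Proof.* **Step 1. Imitate a constant force.** Let $F\in\mathcal S$, and let $y$ be a smooth solution of $\partial_ty=\Delta y-B(y)+F$ on $[0,\tau]$. We claim that $y(0)\xrightarrow{\tau}y(\tau)$.

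Let $y_n$ start at $y(0)$, jump by $\tau F/n$ at the times $j\tau/n$, $1\le j\le n$, and evolve without forcing in between. Put $q_n(t)=\frac\tau n\lfloor nt/\tau\rfloor-t$. Then $z_n=y_n-q_nF$ is continuous and solves
$$\partial_tz_n=\Delta(z_n+q_nF)-B(z_n+q_nF)+F.$$
Since $|q_n|\le\tau/n$, continuous dependence shows that $z_n$ exists on $[0,\tau]$ for large $n$ and converges to $y$ in $C([0,\tau];X)$. The claim follows from (a) and (b).

**Step 2. Imitate the linearized Euler flow.** Fix $y\in\mathcal D$ and $t>0$, and let $K$ be large. Add $KV$ to the state and apply the force $K^2B(V)-K\Delta V\in\mathcal S$ for a time $t/K$. The state at time $s/K$ is $KV+u_K(s)$, where
$$\partial_su_K=-L_Vu_K+K^{-1}\bigl(\Delta u_K-B(u_K)\bigr),\qquad u_K(0)=y.$$
Put $z=u_K-e^{-sL_V}y$. Since $H^2$ is an algebra,
$$|\langle B(u_K),z\rangle_{H^2}|\le C\|u_K\|_{H^2}^2\|\nabla z\|_{H^2}.$$
The viscous term absorbs the last factor, and we obtain
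$$\frac d{ds}\|z\|_{H^2}^2\le C\|z\|_{H^2}^2+CK^{-1}\bigl(1+\|z\|_{H^2}^4\bigr),\qquad z(0)=0.$$
Thus $u_K$ exists on $[0,t]$ for large $K$, and $u_K(t)\to e^{-tL_V}y$ in $H^2$, hence in $X$.

Subtracting $KV$ at the end gives $y\xrightarrow{t/K}u_K(t)$. By (a), $y\xrightarrow{0}e^{-tL_V}y$. Replacing $V$ by $-V$ extends this to negative $t$. For $w\in\mathcal S$, we conclude that
$$y\xrightarrow{0}e^{-tL_V}y\xrightarrow{0}e^{-tL_V}y+cw\xrightarrow{0}y+c\,e^{tL_V}w.\qquad∎$$

The next lemma is proved in Appendix A.

**Lemma 3.6.** *Let $\mathcal S$ be a closed subspace of $\mathcal D$ that contains $\mathcal P\operatorname{div}R$ for all symmetric $R\in C_c^\infty(G_1)$. Suppose that $\mathcal S$ is invariant under the group $e^{tL_V}$ whenever $V,\Delta V,B(V)\in\mathcal S$. Then $\mathcal S=\mathcal D$.*

By (c) and Lemma 3.5, our space $\mathcal S$ equals $\mathcal D$. Any state in $X$ becomes smooth after an arbitrarily short unforced evolution. Therefore (a) and (b) give
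$$y\xrightarrow{0}\widetilde y\qquad\text{for all }y\in X,\ \widetilde y\in\mathcal D.\tag{3.4}$$

### 3.4. Proof of Theorem 3.1

*Proof.* All programs are run with the Brownian switches of Section 2.3. Their cost is finite because they contain finitely many pulses.

**Step 1. Reach a trajectory.** First let $\bar y=0$, and take $\varepsilon_0$ from Proposition 3.4 with $T'=T/2$ and $\delta=1/2$. By (3.4), a program of duration at most $T/2$ brings $y_0$ within $\varepsilon_0$ of zero. Proposition 3.4 then brings the state to zero, where it remains with $\sigma=0$.

For a general $\bar y$, steer the state to zero at time $T/4$. By (3.4), a program of duration at most $T/4$ leads from zero to a point as close as we wish to $\bar y(T/2)$. Wait at rest and start this program so that it ends at $T/2$. Proposition 3.4 on $I=[T/2,T]$ completes the proof of (i).

**Step 2. Approximate a random target.** The filtration is left-continuous. We may therefore assume that $\xi$ takes finitely many values in $\mathcal D$ and is $\mathcal F_{T-\tau}$-measurable for some $\tau\in(0,T)$. Steer the state to zero at $T-\tau$. On each level set of $\xi$, choose by (3.4) a program of duration at most $\tau$ that ends close to the corresponding value. Start it so that it ends at $T$. This proves (ii).

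**Step 3. Bound the cost from both sides.** The upper bound in (iii) is Proposition 3.4 with $\bar y=0$.

For the lower bound, take $\psi=\cos(x_1)\mathbf e_2$ and $y_0=\varepsilon\psi$, and suppose that $y(T)=0$. Testing the equation against $e^t\psi$ and taking expectations gives
$$\varepsilon\le C\,\mathbb E\int_0^T\|y\|_{L^2}^2\,dt.$$
By the energy identity and Poincaré's inequality, the last expectation is at most $C\varepsilon^2$ plus the cost. The cost is therefore at least $c\varepsilon$ for some $c>0$ and all small $\varepsilon$. ∎

## 4. Exact Controllability to Terminal Random Targets

### 4.1. Formulation of the problem and the controllability result

We now let the diffusion control act everywhere, as in [TZ, LW1], but we still use no drift control. The noise coefficient $g$ may then act on the whole torus.

**Theorem 4.1.** *Let $G_0=\mathbb T^d$, $T>0$ and $y_0\in X$. For every $\xi\in L^\infty_{\mathcal F_T}(\Omega;H^{80}\cap H)$, there is a control for which (1.1) has a regular solution with $y(T)=\xi$ almost surely.*

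The exponent $80$ is not optimized. The target need not be analytic in space, and it may depend on the entire Brownian path.

### 4.2. Proof of Theorem 4.1

*Proof.* We use Proposition 2.2 with $m=3$, $J=7$ and $\chi\equiv1$. Let $\Pi_\Lambda$ be the projection onto the frequencies $|k|\le\Lambda$, and put $\mathcal Ru=2D\Delta^{-1}u$. For $u\in X^6$,
$$\operatorname{div}\mathcal Ru=u,\qquad\|\mathcal Ru\|_7\le C\|u\|_6.$$

**Step 1. Construct an adapted approximate trajectory.** The map $\mathcal G(y)=\Delta y-B(y)$ is Lipschitz on bounded sets from $H^{s+2}\cap H$ to $H^s\cap H$, for $s\ge1$. Define
$$Y_0(t)=\mathbb E[\xi\mid\mathcal F_t],\qquad Y_j(t)=\mathbb E\Bigl[\xi-\int_t^T\mathcal G(Y_{j-1}(s))\,ds\Bigm|\mathcal F_t\Bigr],\qquad1\le j\le35.$$
Each step is a lifting by conditional expectation, as in [LW1, §2.2]. By induction, $Y_j$ has bounded continuous paths in $H^{80-2j}$, with a deterministic bound, and
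$$\|Y_j(t)-Y_{j-1}(t)\|_{H^{80-2j}}\le C(T-t)^j\quad\text{a.s.}$$

Put $\bar y=Y_{35}$ and $f=\mathcal G(Y_{35})-\mathcal G(Y_{34})$. Then $\|\bar y(t)\|_7\le\bar r$ for a deterministic $\bar r$. Martingale representation gives $Z\in L^2_{\mathbb F}(0,T;H)$ such that
$$d\bar y=\bigl(\mathcal G(\bar y)-f\bigr)\,dt+Z\,dW,\qquad\bar y(T)=\xi,\qquad\|f(t)\|\le C(T-t)^{35}.$$
If $\sigma$ is the sum of $Z$ and of pulses, then $u=y-\bar y$ solves (2.5) path by path. All constants below are deterministic.

**Step 2. Halve the remaining time.** Let $\tau$ be a sufficiently small power of $1/2$, and suppose that $u_0=u(T-\tau)$ satisfies $\|u_0\|\le\tau^{35}$. Realize the stress $\mathcal R\Pi_\Lambda u_0$ with
$$\Lambda=\tau^{-1},\qquad\beta=C\tau^{29},\qquad N=\tau^{-14}.$$
The three terms on the right of (2.12) are $O(\tau^{42})$, $O(\tau^{36})$ and $O(\tau^{36})$. Also, $\|(e^{t_*\Delta}-1)\Pi_\Lambda u_0\|\le C\tau^{47}$. Hence
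$$u(T-\tau+t_*)=e^{t_*\Delta}(1-\Pi_\Lambda)u_0+O(\tau^{36})\quad\text{in }X.$$

Apply no further pulse before $T-\tau/2$. By Duhamel's formula, $\|u\|\le C\tau^{35}$ on this interval, and the terms $L_{\bar y}u$, $B(u)$ and $f$ contribute $O(\tau^{35+1/2})$. Thus
$$\|u(T-\tau/2)\|\le e^{-1/(2\tau)}\tau^{35}+C\tau^{35+1/2}\le(\tau/2)^{35}.$$
On the whole interval $[T-\tau,T-\tau/2]$ we have $\|u\|\le C\tau^{1/2}$, and the pulses cost at most $CN^2\beta\le C\tau$. Fix a dyadic $\tau_0<T/2$ such that all of this holds for every dyadic $\tau\le\tau_0$.

**Step 3. Start the iteration.** Choose an integer $p$ such that $\|\mathcal R\bar y(t)\|_7\le p\beta_0$ for all $t$, almost surely. For large $N$, put $t_1=T-\tau_0-pd^2/N>0$. By Theorem 3.1, steer $y$ to zero at time $t_1$. From then on, let $\sigma$ be the sum of $Z$ and of pulses.

We have $u(t_1)=-\bar y(t_1)$. Realize the stress $p^{-1}\mathcal Ru(t_1)$ a total of $p$ times, with $\beta=\beta_0$. Since $\|u(t_1)\|_2\le\bar r$, estimates (2.2) and (2.12) show that after the $i$-th realization
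$$u=(1-i/p)\,u(t_1)+O(N^{-1/2})\quad\text{in }X.$$
For sufficiently large $N$, it follows that $\|u(T-\tau_0)\|\le\tau_0^{35}$ almost surely.

**Step 4. Pass to the terminal time.** Apply Step 2 with $\tau=2^{-n}\tau_0$, $n\ge0$. The costs are summable, so $\sigma\in L^2_{\mathbb F}(0,T;H)$. The difference $u$ is bounded and tends to zero in $X$ as $t\to T$. Therefore $y$ extends to a regular solution on $[0,T]$, and $y(T)=\bar y(T)=\xi$ almost surely. ∎

## Appendix A. Proof of the Density Lemma

*Proof of Lemma 3.6.* Let $\mathcal N$ be the space of divergence-free vector distributions that annihilate $\mathcal S$. By the Hahn–Banach theorem, a field in $\mathcal D$ belongs to $\mathcal S$ exactly when $\mathcal N$ annihilates it. We must show that $\mathcal N$ consists of constants.

Testing against $\mathcal P\operatorname{div}R$ shows that each $\psi\in\mathcal N$ satisfies $D\psi=0$ in $G_1$. Hence $\psi$ is a rigid motion there:
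$$\psi=c+\Theta x\quad\text{in }G_1,\qquad c\in\mathbb R^d,\quad\Theta^\top=-\Theta.\tag{A.1}$$

**Step 1. Find flows that preserve $\mathcal S$.** Let $\mathcal V$ be the set of fields $V=\mathcal P\operatorname{div}R$, where $R\in C_c^\infty(G_2)$ is symmetric and satisfies $R(\iota x)=\pm\iota R(x)\iota$ for each coordinate reflection $\iota$. The sign may depend on $\iota$. Every symmetric $R\in C_c^\infty(G_2)$ is a sum of $2^d$ such matrix fields.

For $V\in\mathcal V$, both $V$ and $\Delta V$ belong to $\mathcal S$. The vorticity matrix $(A_V)_{ij}=\partial_jV_i-\partial_iV_j$ is supported in $G_2$, and $B(V)=\mathcal P(A_VV)$. The field $F=A_VV$ satisfies $F(\iota x)=\iota F(x)$ for each reflection. Averaging over the group generated by the reflections gives
$$\int_{G_1}F\cdot(c+\Theta x)\,dx=0.$$
By (A.1), $\mathcal N$ annihilates $B(V)$, so $B(V)\in\mathcal S$. Thus $\mathcal S$ is invariant under $e^{tL_V}$. Being closed, it is also invariant under $L_V$.

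Write $[V,\psi]=V\cdot\nabla\psi-\psi\cdot\nabla V$. For a divergence-free distribution $\psi$, this field is divergence-free, and integration by parts gives
$$\langle\psi,L_Vw\rangle=-\langle[V,\psi]+A_V\psi,\,w\rangle,\qquad w\in\mathcal D.\tag{A.2}$$

**Step 2. Prove nondegeneracy.** We claim that for every $x_0\notin\overline{G_2}$, every $e\in\mathbb R^d\setminus\{0\}$ and every multi-index $\nu$, some $V\in\mathcal V$ satisfies $\partial^\nu(e\cdot V)(x_0)\ne0$.

Suppose not. Then $D\mathcal P(e\,\partial^\nu\delta_{x_0})=0$ in $G_2$. Away from $x_0$, we have
$$\mathcal P(e\,\partial^\nu\delta_{x_0})=-\nabla p,\qquad p=\Delta^{-1}(e\cdot\nabla)\partial^\nu\delta_{x_0},$$
and $p$ is harmonic there. Thus $\nabla^2p$ vanishes in $G_2$, and by analyticity it vanishes on $\mathbb T^d\setminus\{x_0\}$.

In particular, $\partial_1^2p$ is a finite combination of derivatives of $\delta_{x_0}$. Comparing Fourier coefficients shows that the polynomial $|k|^2$ divides $k_1^2(e\cdot k)k^\nu$. This is impossible, because $|k|^2$ is irreducible over $\mathbb R$ when $d\ge2$.

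**Step 3. Exclude rotations.** Let $\psi\in\mathcal N$ satisfy (A.1), and let $V\in\mathcal V$. By (A.2),
$$\psi'=[V,\psi]+\mathcal P(A_V\psi)\in\mathcal N.$$
Outside $\overline{G_2}$ we have $V=\nabla p_1$ and $\mathcal P(A_V\psi)=\nabla p_2$, where $p_1,p_2$ are periodic and harmonic there. On $G_1\setminus\overline{G_2}$, the antisymmetry of $\Theta$ gives
$$\psi'=\nabla P,\qquad P(x)=p_2(x)-(c+\Theta x)\cdot\nabla p_1(x).$$
Since $D\psi'=0$ in $G_1$, the Hessian of $P$ vanishes on this shell. By analyticity, it vanishes on the connected set $\mathbb R^d\setminus(\overline{G_2}+2\pi\mathbb Z^d)$.

Compare the Hessians at $x$ and $x+2\pi\mathbf e_i$. We obtain $\nabla^2(\Theta\mathbf e_i\cdot V)=0$ outside $\overline{G_2}$, for every $V\in\mathcal V$. Step 2 forces $\Theta\mathbf e_i=0$ for all $i$.

Consequently, every element of $\mathcal N$ is the sum of a constant and an element of
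$$\mathcal N_0=\{\psi\in\mathcal N:\ \psi=0\text{ in }G_1\}.$$

**Step 4. Transport the support.** Let $\psi\in\mathcal N_0$ and $V\in\mathcal V$. By Steps 1 and 3, there is a unique $\psi(t)\in\mathcal N_0$ such that
$$\langle\psi(t),w\rangle=\langle\psi,e^{tL_V}w\rangle,\qquad w\in\mathcal D.$$
It depends smoothly on $t$ as a distribution.

Since $A_V\psi(t)=0$, formula (A.2) shows that the divergence-free distribution $\partial_t\psi(t)+[V,\psi(t)]$ annihilates $\mathcal D$. It is therefore constant in space. It also vanishes in $G_1$, so it is zero. Hence $\psi(t)$ is the push-forward of $\psi$ by the flow of $V$.

Let $\Sigma$ be the closure of the union of the supports of all elements of $\mathcal N_0$. We have shown that $\Sigma$ is invariant under the flow of every $V\in\mathcal V$. Moreover, $\Sigma$ does not meet $G_1$. By Step 2 with $\nu=0$, the fields in $\mathcal V$ span $\mathbb R^d$ at every point of $\Sigma$. Applying the inverse function theorem to a composition of $d$ flows shows that $\Sigma$ is open.

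The set $\Sigma$ is thus an open, closed and proper subset of the connected torus, so it is empty. Hence $\mathcal N_0=\{0\}$ and $\mathcal S=\mathcal D$. ∎
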